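# Existence of solutions of hyperbolic obstacle problems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the obstacle problem for the wave equation has a global solution of finite energy whose reaction is concentrated on the contact set. The result holds in every space dimension when the obstacle and the coefficients are locally Lipschitz continuous. For the d'Alembert operator in dimension at most three it holds for arbitrary obstacles and applies to measure data. The main step is a lower semicontinuity property of the indefinite Lagrangian, obtained by studying the averages of the energy-momentum tensor near the points where the energy concentrates.

## 1. Introduction

Let $\Omega$ be a bounded open set in $\mathbb R^N$, $N\ge1$, let $Q=(0,T)\times\Omega$, and let
$$\mathcal Au=-\sum_{i,j=1}^N D_i(a_{ij}D_ju),\tag{1.1}$$
where the matrix $A=(a_{ij})$ depends only on $x$ and is symmetric, bounded, and uniformly positive definite. Given an obstacle $\psi$ on $\Omega$ and a load $f$, we look for a function $u$ and a Radon measure $\lambda\ge0$, the obstacle reaction, such that
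$$\begin{cases}u_{tt}+\mathcal Au=f+\lambda&\text{in }Q,\\ u\ge\psi&\text{in }Q,\\ u=\psi&\lambda\text{-a.e. in }Q,\end{cases}\tag{1.2}$$
with $u=0$ on $\partial\Omega$ and with prescribed initial position and velocity. For $N=2$ this describes a membrane vibrating against a rigid body. The last line, the complementarity condition, says that the obstacle acts only where it is touched. Without it, every supersolution above $\psi$ would be a solution.

In the stationary case, Dall'Aglio and Dal Maso [8] determined where the reaction is concentrated when the datum is a measure. Under mild assumptions on the obstacle, they proved that complementarity holds after one removes the negative part of the datum carried by sets of capacity zero. They also gave an example in which it fails otherwise. For (1.2) the same question arises with smooth data, because impacts make $\lambda$ singular, and it is the essential difficulty of the existence problem.

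The case $N=1$ was studied by Amerio and Prouse [1] and by Schatzman [21]; see also [2], [20], and [11]. In higher dimension, existence has been proved when the constraint acts on the boundary ([18], [17]) and when the equation contains a viscous term ([16], [5]). For the undamped equation, Bonafini, Novaga, and Orlandi [4] construct weak solutions in every dimension, but their notion of solution does not include complementarity. To our knowledge the existence of a solution of (1.2) has remained open for all $N\ge2$.

We prove (Theorems 4.1 and 4.2) that (1.2) has a solution, for all admissible initial data of finite energy and in every dimension, if $A$ and $\psi$ are locally Lipschitz continuous. No concavity of $\psi$, smallness of the data, or regularity of $\partial\Omega$ is required. If $\mathcal A=-\Delta$ and $N\le3$, the corresponding variational inequality has a solution for an arbitrary obstacle, possibly thin, and complementarity holds whenever $\psi$ is quasi upper semicontinuous. This gives an evolutionary counterpart of the decomposition of the reaction found in [8] (Corollary 4.3). Our solutions satisfy the energy inequality. We prove neither conservation of energy nor uniqueness.

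The solutions are limits of solutions $u_k$ of penalized problems. For $N\ge2$ the energy estimates do not give uniform convergence. The functions $u_k$ might therefore touch the obstacle along thin spikes, which disappear in the limit while the force they transmit does not. To exclude this we prove that the Lagrangian
$$A\nabla u_k\cdot\nabla u_k-|D_tu_k|^2+2W_k,$$
where $W_k$ is the penalty energy, is lower semicontinuous along the sequence (Lemma 3.4). The Lagrangian is not convex, and compensated compactness controls its oscillations but not its concentrations. We use two further facts. First, if an average of the Lagrangian is negative, the corresponding average of the energy-momentum tensor is invertible (Lemma 3.2). Second, a tensor with bounded divergence cannot concentrate through invertible averages (Lemma 3.1).

The second fact belongs to a known circle of ideas. Its analogue for a single measure is due to De Philippis and Rindler [10]. For sequences it is closely related to Serre's compensated integrability [22] and to Bouchitté's vanishing mass conjecture, proved by Gennaioli and Rindler [13]. We give a direct proof based on the heat flow, which has been used for measures under differential constraints by Stolyarov [23]. For irregular obstacles the energy-momentum tensor is not available, and we use instead a mean value inequality for supersolutions (Lemma 3.5).

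## 2. Notation and preliminary results

We put $n=N+1$ and write $z=(t,x)$. The symbols $D$ and $\operatorname{div}$ refer to all $n$ variables, and $\nabla$ to $x$ alone. Let
$$g=\begin{pmatrix}-1&0\\0&A\end{pmatrix},\qquad q(\xi)=g\xi\cdot\xi,$$
so that $u_{tt}+\mathcal Au=-\operatorname{div}(gDu)$. When $A=I$ this operator is denoted by $\Box$. Note that $g$ has exactly one negative eigenvalue. For a matrix field $S$, $|S|$ is the operator norm and $(\operatorname{div}S)_\alpha=\sum_\beta D_\beta S_{\alpha\beta}$.

Capacity and the related notions are those associated with $H^1$, in $\Omega$ or in $Q$ (see [14]). Sobolev functions are identified with their quasi continuous representatives, and "q.e." stands for "quasi everywhere". We shall use the following facts.

(C1) If $I\subset\subset(0,T)$ and $Z\subset\Omega$, the capacity of $I\times Z$ in $Q$ is at most $C_I$ times the capacity of $Z$ in $\Omega$. Hence exceptional sets and quasi continuity pass from $\Omega$ to $Q$.

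(C2) A non-negative distribution $\lambda\in H^{-1}(Q)$ is a Radon measure which vanishes on sets of capacity zero, and $\langle\lambda,w\rangle=\int w\,d\lambda$ for every $w\in H^1_0(Q)$ (see [6]).

(C3) Every non-negative quasi lower semicontinuous function on $\Omega$ is the q.e. limit of an increasing sequence in $H^1_0(\Omega)$ ([9], Lemma 1.5).

For $\psi\colon\Omega\to\overline{\mathbb R}$ let
$$K_\psi=\{w\in H^1_0(\Omega):w\ge\psi\text{ q.e. in }\Omega\}.$$
This set is closed and convex. It contains the minimum of any two of its elements, and every function of $H^1_0(\Omega)$ lying a.e. above one of its elements. The space
$$\mathcal V=L^2(0,T;H^1_0(\Omega))\cap H^1(0,T;L^2(\Omega))$$
is endowed with the norm of $H^1(Q)$ and embeds in $C([0,T];L^2(\Omega))$. We denote by $\mathcal K_\psi$ the set of all $v\in\mathcal V$ with $v(t)\in K_\psi$ for a.e. $t$.

We fix data
$$u_0\in K_\psi,\qquad u_1\in L^2(\Omega),\qquad f\in L^2(Q),\tag{2.1}$$
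and for $u,w\in\mathcal V$ we set
$$\Lambda_u(w)=\int_Q(gDu\cdot Dw-fw)\,dz-\int_\Omega u_1w(0)\,dx.$$

**Definition 2.1.** A function $u\in\mathcal V$ is a solution of the hyperbolic obstacle problem $HP(f,\psi)$, with initial data $u_0$ and $u_1$, if

(a) $u\in L^\infty(0,T;H^1_0(\Omega))$, $u_t\in L^\infty(0,T;L^2(\Omega))$, $u(0)=u_0$, and $u(t)\in K_\psi$ for every $t$;

(b) $\Lambda_u(v-u)\ge0$ for every $v\in\mathcal K_\psi$ which coincides with $u$ for $t$ near $T$.

The initial velocity enters through (b), which allows an impact at $t=0$. Taking $v=u+\varphi$, with $0\le\varphi\in C_c^\infty(Q)$, we see that
$$\lambda:=u_{tt}+\mathcal Au-f$$
is a non-negative element of $H^{-1}(Q)$. This measure is the obstacle reaction.

Given $\mathcal D\subset K_\psi$, let $\mathcal P(\mathcal D)$ be the set of continuous piecewise affine maps from $[0,T]$ to $H^1_0(\Omega)$ with nodal values in $\mathcal D$.

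**Lemma 2.2.** *Let $\mathcal D$ be dense in $K_\psi$. Then $\mathcal P(\mathcal D)$ is dense in $\mathcal K_\psi$. Moreover, a function $u$ satisfying* (a) *is a solution of $HP(f,\psi)$ provided that*
$$\Lambda_u(\varphi(v-u))\ge0\tag{2.2}$$
*for every $v\in\mathcal P(\mathcal D)$ and every non-negative $\varphi\in C_c^\infty([0,T)\times\Omega)$.*

*Proof.* Let $v\in\mathcal K_\psi$. Extend it by even reflection across $t=0$ and $t=T$, and mollify in $t$. This gives smooth maps with values in $K_\psi$ which converge to $v$ in $\mathcal V$. Interpolating them, and then moving the nodal values slightly into $\mathcal D$, we obtain the first assertion. By continuity, (2.2) extends to all $v\in\mathcal K_\psi$.

Now let $v$ be as in (b) and put $w=v-u$. Choose $\zeta_j\in C_c^\infty([0,T)\times\Omega)$ converging to $w$ in $\mathcal V$, and set
$$w_j=(w^+\wedge\zeta_j^+)-(w^-\wedge\zeta_j^-).$$
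Then $w_j\to w$ in $\mathcal V$. Since $u+w_j\ge u\wedge v$, we have $u+w_j\in\mathcal K_\psi$. Applying (2.2) to this function, with $\varphi=1$ on the support of $\zeta_j$, we get $\Lambda_u(w_j)\ge0$. Hence $\Lambda_u(w)\ge0$. $\square$

We next recall the penalized problem. Let $\varepsilon>0$ and let $\chi\colon\Omega\to\mathbb R$ be measurable, with $\chi\le u_0$ a.e. The map $w\mapsto(\chi-w)^+$ is Lipschitz continuous on $L^2(\Omega)$. By the linear theory ([19], Chapter 3) and the contraction principle, the problem
$$u_{tt}+\mathcal Au=f+\lambda,\qquad\lambda=\tfrac1\varepsilon(\chi-u)^+,\qquad u(0)=u_0,\quad u_t(0)=u_1\tag{2.3}$$
has a unique solution in $C([0,T];H^1_0(\Omega))\cap C^1([0,T];L^2(\Omega))$. It satisfies $\Lambda_u(w)=\int_Q\lambda w\,dz$ for every $w\in\mathcal V$ with $w(T)=0$. Put
$$W=\tfrac1{2\varepsilon}\big((\chi-u)^+\big)^2,\qquad E_u(t)=\tfrac12\int_\Omega\big(|u_t(t)|^2+A\nabla u(t)\cdot\nabla u(t)\big)\,dx,$$
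and let $E_0$ be the energy of $(u_0,u_1)$. The energy identity reads
$$E_u(t)+\int_\Omega W(t)\,dx=E_0+\int_0^t\!\!\int_\Omega fu_t\,dx\,ds.$$
By Gronwall's lemma,
$$\sup_{0\le t\le T}\int_\Omega\big(|Du(t)|^2+2W(t)\big)\,dx\le C_0,\tag{2.4}$$
with $C_0$ independent of $\chi$ and $\varepsilon$.

By (2.4) and the Ascoli–Arzelà theorem, every sequence of solutions of problems (2.3) has a subsequence converging in $C([0,T];L^2(\Omega))$ and weakly in $H^1(Q)$. The limit $u$ satisfies $u(0)=u_0$ and $\|\nabla u(t)\|_{L^2}^2\le C_0$ for every $t$. By lower semicontinuity, $u_t\in L^\infty(0,T;L^2(\Omega))$ and
$$E_u(t)\le E_0+\int_0^t\!\!\int_\Omega fu_t\,dx\,ds\qquad\text{for a.e. }t.\tag{2.5}$$
If $\chi$ is fixed and $\varepsilon\to0$, then (2.4) also gives $u(t)\ge\chi$ a.e. in $\Omega$, for every $t$.

## 3. Some results on the Lagrangian

In this section $A$ is continuous in $\Omega$. With a function $w\in H^1(Q)$ and a non-negative function $W\in L^1(Q)$ we associate
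$$\mathcal L=q(Dw)+2W,\qquad\mathcal E=|Dw|^2+2W,\qquad S=Dw\otimes gDw-\tfrac12\mathcal L\,I.\tag{3.1}$$
These are the Lagrangian, a density comparable to the energy, and the energy-momentum tensor. Our aim is Lemma 3.4, on the lower semicontinuity of $\mathcal L$. The first two lemmas deal with concentrations and the third with oscillations.

Let $\mathbb T=\mathbb R^n/\mathbb Z^n$, let $p_s$ be the heat kernel of $\mathbb T$, and write $V_s=p_s*V$. The parameter $s$ is unrelated to the time variable $t$.

We call a smooth function $\omega\ge0$ on $\mathbb R$ a *profile* if it vanishes on a left half-line and has integral one. For a profile $\omega$ we put
$$X_\omega(h)=\int_{-\infty}^h(1-e^{y-h})\,\omega(y)\,dy.$$
Then
$$0\le X_\omega\le1,\qquad0\le X_\omega'\le\sup\omega,\qquad X_\omega'+X_\omega''=\omega,\tag{3.2}$$
and $X_\omega'$ is again a profile.

For $L\ge1$ and $M>0$ we fix a profile $\omega\le1/L$ supported in $[\log M,\log M+2L]$, and we denote $X_\omega$ by $X_{L,M}$. Since $1-X_\omega(h)\le\int_{\mathbb R}e^{y-h}\omega(y)\,dy$, we have
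$$X_{L,M}(\log r)=0\ \text{ for }0<r\le M,\qquad r\big(1-X_{L,M}(\log r)\big)\le Me^{2L}\ \text{ for }r>0.\tag{3.3}$$
Thus $X_{L,M}(\log\rho)$ selects the region where a density $\rho$ is large.

**Lemma 3.1.** *Let $S$ be an $n\times n$ matrix field on $\mathbb T$, and let $\ell$ and $\rho$ be real functions. Assume that $S$, $\operatorname{div}S$, $\ell$, $\rho$ are integrable, that*
$$\rho\ge1+|S|+|\operatorname{div}S|+|\ell|,$$
*and that, for some $c>0$,*
$$|S_s(z)\xi|\ge c\,(\ell_s(z))^-\,|\xi|\qquad\text{for all }s>0,\ z\in\mathbb T,\ \xi\in\mathbb R^n.\tag{3.4}$$
*Then there is a constant $C=C(n,c)$ such that*
$$\int_{\mathbb T}X_{L,M}(\log\rho)\,\ell\,dz\ge-\frac C{\sqrt L}\,\|\rho\|_{L^1}$$
*for every $L\ge1$ and every $M\ge\|p_1\|_{L^\infty}\|\rho\|_{L^1}$.*

*Proof.* For $s>0$ all the convolutions are smooth, $\rho_s\ge1$, and $\int\rho_s=\|\rho\|_{L^1}=:R$. Put $h=\log\rho_s$. Double integrals are taken over $s\in(0,1)$ and $z\in\mathbb T$.

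*Step 1.* Let $V$ be a real function with $|V|\le\rho$. Both $V_s$ and $\rho_s$ solve the heat equation, and
$$D\rho_s=\rho_sDh,\qquad DV_s=\rho_sD(V_s/\rho_s)+V_sDh.$$
Integrating by parts and using (3.2), we find
$$\frac d{ds}\int\frac{V_s^2}{\rho_s}=-2\int\rho_s\,|D(V_s/\rho_s)|^2\tag{3.5}$$
and, for every profile $\omega$,
$$\frac d{ds}\int X_\omega(h)V_s=-\int\omega(h)V_s|Dh|^2-2\int X_\omega'(h)\,\rho_s\,Dh\cdot D(V_s/\rho_s).\tag{3.6}$$
We have $0\le V_s^2/\rho_s\le\rho_s$ and $0\le X_\omega(h)\rho_s\le\rho_s$. Hence (3.5), and (3.6) with $V=\rho$, give
$$\iint\rho_s\,|D(V_s/\rho_s)|^2\le\frac R2,\qquad\iint\omega(h)\rho_s|Dh|^2\le R.\tag{3.7}$$

From now on $\omega$ is the profile defining $X=X_{L,M}$. Both $\omega$ and $X'$ are profiles bounded by $1/L$. The second estimate in (3.7) therefore yields
$$\iint\big(\omega(h)^2+X'(h)^2\big)\rho_s|Dh|^2\le\frac{2R}L.\tag{3.8}$$

*Step 2.* Let $\Theta=S_s/\rho_s$. Then
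$$\operatorname{div}S_s=\rho_s\operatorname{div}\Theta+S_sDh,\qquad|\operatorname{div}S_s|\le\rho_s.$$
Taking $\xi=Dh$ in (3.4), we obtain
$$c\,(\ell_s)^-|Dh|\le\rho_s\big(1+|\operatorname{div}\Theta|\big).\tag{3.9}$$

*Step 3.* We integrate (3.6), with $V=\ell$, over $0<s<1$. At $s=1$ we have $\rho_1\le M$, hence $X(h)=0$. As $s\to0$ we have $\rho_s\to\rho$ and $\ell_s\to\ell$ in $L^1$, so that $\int X(h)\ell_s\to\int X(\log\rho)\ell$. Using (3.9) we get
$$\int X(\log\rho)\,\ell\ge-\frac1c\iint\omega(h)\rho_s|Dh|\big(1+|\operatorname{div}\Theta|\big)-2\iint X'(h)\rho_s|Dh|\,|D(\ell_s/\rho_s)|.$$
The conclusion follows from the Cauchy–Schwarz inequality, from (3.8), and from the first estimate in (3.7), applied to $\ell$ and to the entries of $S$. $\square$

The next lemma provides condition (3.4) for the tensor in (3.1). Here we use that $g$ has only one negative eigenvalue.

**Lemma 3.2.** *Let $z_0\in Q$ and $\sigma>0$. There exist a ball $B\subset\subset Q$, with centre $z_0$ and radius less than $1/2$, and a constant $c>0$ with the following property. If $\mathcal L$, $\mathcal E$, $S$ are as in (3.1), $\pi$ is a bounded non-negative measurable function on $B$, and*
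$$\bar S=\int_B\pi S\,dz,\qquad\bar\ell=\int_B\pi(\mathcal L+\sigma\mathcal E)\,dz,$$
*then $|\bar S\xi|\ge c\,(\bar\ell)^-|\xi|$ for every $\xi\in\mathbb R^n$.*

*Proof. Step 1.* Let $g_0=g(z_0)$. Given a symmetric matrix $m\ge0$ and a number $b\ge0$, put
$$\mathcal L_0=\operatorname{tr}(mg_0)+2b,\qquad S_0=mg_0-\tfrac12\mathcal L_0I.$$
We claim that $S_0$ is invertible whenever $\mathcal L_0<0$.

Otherwise $\mathcal L_0/2$ is a negative eigenvalue of $mg_0$, and hence of the symmetric matrix $H=m^{1/2}g_0m^{1/2}$. This matrix has at most one negative eigenvalue, counted with multiplicity. Indeed, if $H$ were negative definite on a two-dimensional subspace, $g_0$ would be negative definite on its image under $m^{1/2}$, which would also be two-dimensional. Consequently
$$\tfrac12\mathcal L_0\le\operatorname{tr}H=\operatorname{tr}(mg_0)\le\mathcal L_0,$$
which contradicts $\mathcal L_0<0$.

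By compactness there is $c_0>0$ such that
$$|S_0\xi|\ge c_0|\xi|\qquad\text{whenever }\operatorname{tr}m+2b=1\text{ and }\mathcal L_0\le-\sigma/2.\tag{3.10}$$

*Step 2.* Choose $B$ so small that $\delta:=\sup_B|g-g_0|\le\min\{\sigma/2,c_0/3\}$. We may assume that $\bar\ell<0$ and, multiplying $\pi$ by a constant, that $\int_B\pi\mathcal E=1$. Take
$$m=\int_B\pi\,Dw\otimes Dw,\qquad b=\int_B\pi W.$$
Then $\operatorname{tr}m+2b=1$, and
$$\Big|\int_B\pi\mathcal L-\mathcal L_0\Big|\le\delta,\qquad|\bar S-S_0|\le\tfrac32\delta.$$
As $\int_B\pi\mathcal L<-\sigma$, we have $\mathcal L_0\le-\sigma/2$, and (3.10) gives $|\bar S\xi|\ge c_0|\xi|/2$. Since $(\bar\ell)^-\le\sup_B|g|$, we can take $c=c_0/(2\sup_B|g|)$. $\square$

The following statement is a form of the div-curl lemma (compare [7]), proved by a truncation argument as in [3]. We use the decomposition lemma of Fonseca, Müller, and Pedregal ([12], Lemma 1.2). It states that, if $w_k$ is bounded in $H^1(B)$, then along a subsequence there are functions $v_k\in H^1(B)$ such that $|Dv_k|^2$ is equi-integrable and the measure of $\{v_k\ne w_k\}\cup\{Dv_k\ne Dw_k\}$ tends to zero.

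**Lemma 3.3.** *Let $B\subset\subset Q$ be a ball and let $w_k\rightharpoonup w$ weakly in $H^1(B)$. Assume that $\operatorname{div}(gDw_k)$ is bounded in $L^1(B)$. Then, along a subsequence, there are equi-integrable functions $q_k$ on $B$ such that the measure of $\{q_k\ne q(Dw_k)\}$ tends to zero and*
$$\int_B\varphi q_k\,dz\to\int_B\varphi\,q(Dw)\,dz\qquad\text{for every }\varphi\in C_c^\infty(B).$$

*Proof.* Let $v_k$ be as above and put $q_k=gDw_k\cdot Dv_k$. These functions are equi-integrable by the Cauchy–Schwarz inequality, and they coincide with $q(Dw_k)$ where $Dv_k=Dw_k$. Moreover $v_k\to w$ in measure.

Let $\tau_\delta$ be the truncation at the levels $\pm\delta$. Testing $\operatorname{div}(gDw_k)$ with $\varphi\,\tau_\delta(v_k-w)$, and noting that $\tau_\delta(v_k-w)\to0$ in $L^2(B)$, we obtain
$$\limsup_{k\to\infty}\Big|\int_{\{|v_k-w|<\delta\}}\varphi\,gDw_k\cdot D(v_k-w)\,dz\Big|\le C\delta,$$
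with $C$ independent of $\delta$. The integral over $\{|v_k-w|\ge\delta\}$ tends to zero, because $|D(v_k-w)|^2$ is equi-integrable. Since $\delta$ is arbitrary, $\int_B\varphi\,gDw_k\cdot D(v_k-w)\to0$. It remains to observe that $\int_B\varphi\,gDw_k\cdot Dw\to\int_B\varphi\,q(Dw)$. $\square$

**Lemma 3.4.** *Let $w_k\rightharpoonup w$ weakly in $H^1(Q)$, and let $W_k\ge0$ be bounded in $L^1(Q)$. Define $\mathcal L_k$, $\mathcal E_k$, $S_k$ by (3.1). Assume that $\operatorname{div}(gDw_k)$ and $\operatorname{div}S_k$ are bounded in $L^1_{\rm loc}(Q)$. Then*
$$\liminf_{k\to\infty}\int_Q\varphi\,\mathcal L_k\,dz\ge\int_Q\varphi\,q(Dw)\,dz$$
*for every non-negative $\varphi\in C_c^\infty(Q)$.*

*Proof.* Since $\mathcal E_k$ is bounded in $L^1(Q)$, it is enough to prove, for every $\sigma>0$, that
$$\liminf_{k\to\infty}\int_Q\ell_k\,dz\ge\int_Q\varphi\,q(Dw)\,dz,\qquad\text{where }\ell_k=\varphi(\mathcal L_k+\sigma\mathcal E_k).\tag{3.11}$$
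By a partition of unity, we may assume that $\varphi$ is supported in one of the balls $B$ given by Lemma 3.2 for this $\sigma$. We pass to a subsequence along which the lower limit is a limit and Lemma 3.3 applies.

We regard $B$ as a subset of $\mathbb T$, and we extend by zero the functions containing the factor $\varphi$. The densities
$$\rho_k=1+|\varphi S_k|+|\operatorname{div}(\varphi S_k)|+|\ell_k|+\varphi|Dw_k|^2$$
satisfy $\|\rho_k\|_{L^1(\mathbb T)}\le R$ for some constant $R$. Lemma 3.2, with $\pi(y)=p_s(z-y)\varphi(y)$, shows that $\varphi S_k$ and $\ell_k$ satisfy (3.4) with a constant independent of $k$.

Fix $L\ge1$ and $M\ge\|p_1\|_{L^\infty}R$, and put $\theta_k=1-X_{L,M}(\log\rho_k)$. By Lemma 3.1 and the inequality $\ell_k\ge\varphi\,q(Dw_k)$,
$$\int\ell_k=\int(1-\theta_k)\ell_k+\int\theta_k\ell_k\ge-\frac{CR}{\sqrt L}+\int\theta_k\varphi\,q(Dw_k).\tag{3.12}$$
By (3.3), $\theta_k\varphi|Dw_k|^2\le Me^{2L}$. The functions $q_k$ of Lemma 3.3 are equi-integrable and differ from $q(Dw_k)$ on sets of vanishing measure. Hence
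$$\int\theta_k\varphi\big(q(Dw_k)-q_k\big)\to0.$$
Again by (3.3), $\theta_k=1$ outside the set $\{\rho_k>M\}$, whose measure is at most $R/M$. Therefore
$$\eta(M):=\sup_k\int_{\{\rho_k>M\}}\varphi|q_k|$$
tends to zero as $M\to\infty$, and (3.12) gives
$$\lim_{k\to\infty}\int\ell_k\ge\int\varphi\,q(Dw)-\eta(M)-\frac{CR}{\sqrt L}.$$
Letting $M$ and $L$ tend to infinity, we obtain (3.11). $\square$

For the d'Alembert operator in low dimension, the assumption on $S_k$ can be replaced by a sign condition.

**Lemma 3.5.** *Let $A=I$ and $N\le3$. Let $w_k\rightharpoonup w$ weakly in $H^1(Q)$, with $\Box w_k\in L^2(Q)$ and $\Box w_k\ge0$. Then*
$$\liminf_{k\to\infty}\int_Q\varphi\,q(Dw_k)\,dz\ge\int_Q\varphi\,q(Dw)\,dz$$
*for every non-negative $\varphi\in C_c^\infty(Q)$.*

*Proof. Step 1.* Let $\Gamma$ be the forward fundamental solution of $\Box$. It is supported in $\{|x|\le t\}$, and for $t>0$ its Fourier transform in $x$ is $\sin(t|\xi|)/|\xi|$. Since $N\le3$, it is a non-negative measure.

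Fix $\gamma\in C_c^\infty(-1,1)$, with $0\le\gamma\le1$ and $\gamma=1$ near $0$. Put
$$\gamma_r(t)=\gamma(t/r),\qquad\Gamma_r=\gamma_r\Gamma,\qquad P_r=\delta_0-\Box\Gamma_r.$$
The measure $\Gamma_r$ is non-negative, has mass at most $r^2$, and is supported in $\{|x|\le t\le r\}$. The Fourier transform in $x$ of $P_r$ vanishes for $t\le0$, and for $t>0$ it equals
$$\kappa_r(t,\xi)=-2\gamma_r'(t)\cos(t|\xi|)-\gamma_r''(t)\frac{\sin(t|\xi|)}{|\xi|}.$$
It follows that
$$\int|\kappa_r|\,dt\le\int_0^1\big(2|\gamma'|+t|\gamma''|\big)\,dt,\qquad\int\big|(D_t^2+|\xi|^2)\kappa_r\big|\,dt\le C_r(1+|\xi|).$$
By the first estimate, the Fourier transforms of $P_r$ in all variables are bounded uniformly in $r$. They tend pointwise to $1$ as $r\to0$, because the mass of $\Gamma_r$ tends to zero. Using also the second estimate, we obtain for every $v\in H^1(\mathbb R^n)$
$$\|P_r*v\|_{H^1}\le C\|v\|_{H^1},\qquad\|\Box(P_r*v)\|_{L^2}\le C_r\|v\|_{H^1},\qquad\lim_{r\to0}\|P_r*v-v\|_{H^1}=0.\tag{3.13}$$

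*Step 2.* Multiplying by a cut-off function, we may assume that $w_k\to w$ weakly in $H^1(\mathbb R^n)$ and strongly in $L^2(\mathbb R^n)$, that $\Box w_k\in L^2(\mathbb R^n)$, and that $\Box w_k\ge0$ in a fixed neighbourhood of $\operatorname{supp}\varphi$. For small $r$ we then have the mean value inequality
$$w_k-P_r*w_k=\Gamma_r*\Box w_k\ge0\qquad\text{a.e. on }\operatorname{supp}\varphi.$$
Multiplying it by $\varphi\,\Box w_k$ and integrating by parts, we get
$$\int gDw_k\cdot D(\varphi w_k)\ge\int w_k\,\Box(\varphi\,P_r*w_k).$$
By (3.13), the linear map $v\mapsto\Box(\varphi\,P_r*v)$ is bounded from $H^1$ to $L^2$. For fixed $r$ the right-hand side therefore converges to
$$\int w\,\Box(\varphi\,P_r*w)=\int gDw\cdot D(\varphi\,P_r*w).$$
As $r\to0$, this tends to $\int gDw\cdot D(\varphi w)$. The conclusion follows, since $\int w_k\,gDw_k\cdot D\varphi\to\int w\,gDw\cdot D\varphi$. $\square$

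## 4. Interaction between waves and obstacles

We can now prove our main theorem.

**Theorem 4.1.** *Assume one of the following conditions:*

(i) *$N$ is arbitrary, and $A$ and $\psi$ are locally Lipschitz continuous in $\Omega$;*

(ii) *$N\le3$, $\mathcal A=-\Delta$, and $\psi\colon\Omega\to\overline{\mathbb R}$ is arbitrary.*

*Then, for all data satisfying (2.1), the problem $HP(f,\psi)$ has a solution which satisfies the energy inequality (2.5). In case* (i), *every limit point, as $\varepsilon\to0$, of the solutions of (2.3) with $\chi=\psi$ is such a solution.*

*Proof. Step 1.* We choose obstacles $\chi_k$, parameters $\varepsilon_k$, and a dense subset $\mathcal D$ of $K_\psi$. The corresponding solutions of (2.3) will be denoted by $u_k$, their reactions by $\lambda_k$, and their penalty energies by $W_k$.

In case (i) we take $\chi_k=\psi$, $\mathcal D=K_\psi$, and any sequence $\varepsilon_k\to0$. Along a subsequence, $u_k$ converges to a function $u$ as described at the end of Section 2. For every $t$ we have $u(t)\ge\psi$ a.e., hence q.e., since $\psi$ is continuous.

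In case (ii) we take a countable dense subset $\mathcal D=\{d_1,d_2,\dots\}$ of $K_\psi$, with $d_1=u_0$, and we put $\chi_k=d_1\wedge\dots\wedge d_k\in K_\psi$. For fixed $k$, let $y_k$ be a limit point, as $\varepsilon\to0$, of the solutions of (2.3) with $\chi=\chi_k$. Then $y_k(t)\ge\chi_k$ a.e., so that $y_k(t)\in K_\psi$ for every $t$. Choose $\varepsilon_k$ such that
$$\sup_t\|u_k(t)-y_k(t)\|_{L^2}\le1/k,$$
and let $u$ be the limit of a subsequence of $u_k$. For every $t$ the functions $y_k(t)$ are bounded in $H^1_0(\Omega)$ and converge to $u(t)$ in $L^2(\Omega)$. As $K_\psi$ is weakly closed, $u(t)\in K_\psi$.

In both cases $u$ satisfies (2.5) and condition (a) of Definition 2.1. Moreover, every element of $\mathcal D$ lies a.e. above $\chi_k$ for $k$ large enough.

*Step 2.* Let $\mathcal L_k=q(Du_k)+2W_k$. We claim that
$$\liminf_{k\to\infty}\int_Q\varphi\,\mathcal L_k\,dz\ge\int_Q\varphi\,q(Du)\,dz\tag{4.1}$$
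for every non-negative $\varphi\in C_c^\infty([0,T)\times\Omega)$. By (2.4), the integrals of $|\mathcal L_k|$ over $(0,\delta)\times\Omega$ are at most $C\delta$. It is therefore enough to consider $\varphi\in C_c^\infty(Q)$.

Assume (i). Testing the equation with a non-negative $\zeta\in C_c^\infty(\Omega)$, we obtain
$$\int_Q\zeta\lambda_k\,dz=\int_\Omega\zeta\big(D_tu_k(T)-u_1\big)\,dx+\int_Q(A\nabla u_k\cdot\nabla\zeta-f\zeta)\,dz.$$
By (2.4), $\lambda_k$ is bounded in $L^1_{\rm loc}(Q)$, and so is $\operatorname{div}(gDu_k)=-f-\lambda_k$.

We now compute the divergence of the tensor $S_k$ associated with $u_k$ and $W_k$. If $w\in H^1_{\rm loc}(Q)$ and $F=-\operatorname{div}(gDw)\in L^2_{\rm loc}(Q)$, then
$$\Big(\operatorname{div}\big(Dw\otimes gDw-\tfrac12q(Dw)I\big)\Big)_\alpha=-F\,D_\alpha w-\tfrac12(D_\alpha g)Dw\cdot Dw.\tag{4.2}$$
For smooth $w$ this is the product rule. In general, let $w^j$ be mollifications of $w$. Since $g$ is locally Lipschitz continuous, Friedrichs' commutator lemma ([15], Lemma 17.1.5) gives $-\operatorname{div}(gDw^j)\to F$ in $L^2_{\rm loc}(Q)$. Thus (4.2) passes to the limit.

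We apply (4.2) to $u_k$, with $F=f+\lambda_k$. By the chain rule, $DW_k=\lambda_k(D\psi-Du_k)$. The terms containing $\lambda_kDu_k$ cancel, and we find
$$(\operatorname{div}S_k)_\alpha=-fD_\alpha u_k-\tfrac12(D_\alpha g)Du_k\cdot Du_k-\lambda_kD_\alpha\psi.$$
The right-hand side is bounded in $L^1_{\rm loc}(Q)$. Hence (4.1) follows from Lemma 3.4.

Assume (ii). Let $y$ be the finite energy solution of $\Box y=f$ with zero initial and boundary data. Then $\Box(u_k-y)=\lambda_k\ge0$, so that Lemma 3.5 applies to $u_k-y$. The difference $q(Du_k)-q(D(u_k-y))$ is affine in $Du_k$, and its integral against $\varphi$ passes to the limit. As $W_k\ge0$, we obtain (4.1) in this case too.

*Step 3.* Let $v\in\mathcal P(\mathcal D)$ and let $\varphi\in C_c^\infty([0,T)\times\Omega)$ be non-negative. For large $k$ we have $v\ge\chi_k$ a.e. in $Q$, and therefore
$$\Lambda_{u_k}(\varphi(v-u_k))=\int_Q\varphi\lambda_k(v-u_k)\,dz\ge\int_Q\varphi\lambda_k(\chi_k-u_k)\,dz=2\int_Q\varphi W_k\,dz.$$
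This can be written as
$$\int_Q\varphi\,\mathcal L_k\,dz\le\int_Q\big[\varphi\,gDu_k\cdot Dv+(v-u_k)(gDu_k\cdot D\varphi-f\varphi)\big]\,dz-\int_\Omega u_1\varphi(0)(v(0)-u_0)\,dx.$$
Since $u_k\to u$ strongly in $L^2(Q)$ and weakly in $H^1(Q)$, the right-hand side converges to
$$\Lambda_u(\varphi(v-u))+\int_Q\varphi\,q(Du)\,dz.$$
By (4.1) we conclude that $\Lambda_u(\varphi(v-u))\ge0$. Lemma 2.2 now shows that $u$ is a solution of $HP(f,\psi)$. $\square$

The next theorem shows that these functions solve (1.2). In particular it applies in case (i).

**Theorem 4.2.** *Let $\psi$ be quasi upper semicontinuous, let $u$ be a solution of $HP(f,\psi)$, and let $\lambda$ be its obstacle reaction. Then $\lambda$ vanishes on the subsets of $Q$ of capacity zero, $u\ge\psi$ q.e. in $Q$, and $u=\psi$ $\lambda$-a.e. in $Q$.*

*Proof.* The first assertion is (C2). By Lemma 2.2, $u$ is the limit in $H^1(Q)$ of a sequence in $\mathcal P(K_\psi)$. By (C1), the terms of this sequence are quasi continuous and lie above $\psi$ q.e. in $Q$. A subsequence converges q.e., so that $u\ge\psi$ q.e. in $Q$.

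Applying (C3) to $u_0-\psi$, we find functions $d_j\in K_\psi$ decreasing to $\psi$ q.e. in $\Omega$. Let $\varphi\in C_c^\infty(Q)$, with $0\le\varphi\le1$. The function $v=u-\varphi(u-d_j)^+$ lies above $u\wedge d_j$, and is therefore admissible in Definition 2.1(b). By (C2) this gives
$$\int_Q\varphi(u-d_j)^+\,d\lambda\le0.$$
Thus $u\le d_j$ $\lambda$-a.e. for every $j$. Letting $j\to\infty$ and using (C1), we obtain $u\le\psi$ $\lambda$-a.e. in $Q$. $\square$

We finally return to measure data. Let $N=2$ or $N=3$, and let $\Omega$ have Lipschitz boundary. For a bounded Radon measure $\nu$ on $\Omega$, let $u_\nu$ be the solution in the sense of Stampacchia of $-\Delta u_\nu=\nu$ with zero boundary values. It is quasi continuous and finite q.e. (see [8], Section 2).

Given a bounded Radon measure $\mu$, let $\mu_s^-$ be the part of $\mu^-$ concentrated on a set of capacity zero. If $\psi\in H^1(\Omega)$ and $\mu_s^-\ne0$, no function of $u_\mu+H^1_0(\Omega)$ lies above $\psi$, by Lemma 3.5 of [8]. We therefore measure the energy relative to the potential of $\mu+\mu_s^-$. The reaction then has the same structure as in Theorem 4.5 of [8].

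**Corollary 4.3.** *Let $\psi$ be quasi upper semicontinuous and let $\nu=\mu+\mu_s^-$. Let $u_0\in u_\nu+H^1_0(\Omega)$, with $u_0\ge\psi$ q.e., and let $u_1\in L^2(\Omega)$. Then there is a solution $w$ of $HP(0,\psi-u_\nu)$, with initial data $u_0-u_\nu$ and $u_1$. The function $u=u_\nu+w$ satisfies $u\ge\psi$ q.e. in $Q$ and*
$$u_{tt}-\Delta u=dt\otimes\mu+\lambda,\qquad\lambda=\lambda_0+dt\otimes\mu_s^-,$$
*in the sense of distributions in $Q$. Here $\lambda_0\ge0$ vanishes on sets of capacity zero, and $u=\psi$ $\lambda_0$-a.e. in $Q$.*

*Proof.* The obstacle $\psi-u_\nu$ is quasi upper semicontinuous. Apply Theorem 4.1(ii) and Theorem 4.2, and let $\lambda_0$ be the reaction of $w$. Then $\Box u=dt\otimes\nu+\lambda_0$, which is the stated equation. $\square$

**Remark 4.4.** Definition 2.1 prescribes no law of impact, so uniqueness is not to be expected. We do not know whether a solution can always be found for which (2.5) is an equality. We also do not know whether case (ii) of Theorem 4.1 extends to $N\ge4$, where the fundamental solution is no longer a non-negative measure.
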